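\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[letterpaper,margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mconj}{Mazur's Dimension Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notat}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\GL}{\mathrm{GL}}
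\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Gal}{\mathrm{Gal}}

\begin{document}
\title[Deformation rings at almost all levels]{Galois deformation rings have the expected dimension at almost all levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given any number field and a mod $p$ Galois representation with large image in $\GL_n$ or $\GSp_n$, we show that the new deformation ring has the expected dimension for $100\%$ of admissible levels. The local conditions at the bad places are arbitrary, and no automorphy is used. In particular, Mazur's dimension conjecture and Boston's form of the unramified Fontaine--Mazur conjecture hold for almost all of these rings. For $\GL_n$ with $n \ge 3$, or over a field with a complex place, almost no level carries a geometric lift of a given type.

We also prove the Selmer group analogue of Goldfeld's conjecture for the symplectic representations in a congruence class.
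\end{abstract}

\maketitle

\section{Introduction}

Smith \cite{Smi25} proved that, for every elliptic curve over $\QQ$, half of the quadratic twists have $2^\infty$-Selmer corank $0$ and half have corank $1$. With the $2$-converse theorem announced in \cite{OAI26} (see also \cite{BT26}), this gives Goldfeld's conjecture. So the Selmer groups in a twist family are almost always as small as global duality permits.

The non-abelian counterpart of a Selmer group is a Galois deformation space. Duality again bounds its dimension from below, and the bound is again expected to be sharp.

\begin{mconj}[cf.\ \cite{Maz89}]
Take $F$ to be a number field, $\Sigma$ to be a finite set of places containing those over $p$, and $\rb$ to be an absolutely irreducible mod $p$ representation of $G_{F,\Sigma}$. Then the universal deformation ring of $\rb$ has dimension $1 + h^1(G_{F,\Sigma}, \mathrm{ad}\,\rb) - h^2(G_{F,\Sigma},\mathrm{ad}\,\rb)$.
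\end{mconj}

For characters, this is Leopoldt's conjecture. If we impose conditions from $p$-adic Hodge theory, the expected dimension is often negative, and it can then be exceeded; an elliptic curve over an imaginary quadratic field gives an example. Like twists of rank two, such examples should be rare.

We prove these expectations for almost all members of the family obtained by raising the level of $\rb$.

\begin{notat}
\label{notat:main}
Fix a number field $F$ and an integer $n \ge 2$. Take $G$ to be $\GL_n$ or $\GSp_n$, take $\nu$ to be the determinant or the multiplier, take $G' = \ker \nu$, and take $\fg$ to be the Lie algebra of $G'$ over $\FF_p$. Throughout, the prime $p$ exceeds a constant depending only on $n$ and $[F:\QQ]$.

Fix $\rb: G_F \to G(\FF_p)$ with image containing $G'(\FF_p)$, and fix a character $\psi: G_F \to \Z_p^\times$ lifting $\nu \circ \rb$. All lifts $\rho$, local or global, are required to satisfy $\nu \circ \rho = \psi$. Fix a finite set $\Sigma$ of finite places containing those over $p$ and those where $\rb$ or $\psi$ ramifies.

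For $v \in \Sigma$, take $H_v$ to be the miniversal deformation ring of $\rb|_{G_v}$. Fix a \emph{local condition} $D_v$. This is a nonzero $\Z_p$-flat quotient of $H_v$ such that whether a map out of $H_v$ factors through $D_v$ depends only on the deformation it induces. Writing $h^i_v = \dim H^i(G_v, \fg)$, the \emph{expected relative dimension} is
\[\delta = \sum_{v \in \Sigma} \left(\dim D_v - 1 - h^0_v\right) - \sum_{v \mid \infty} h^0_v.\]
\end{notat}

\begin{defn}
Call a prime $v \notin \Sigma$ \emph{admissible} if $\rb(\mathrm{Frob}\, v)$ is conjugate in $G(\FF_p)$ to a diagonal element on which no root takes the value $1$ and exactly one root $\alpha$ takes the value $\Nm v$. A lift $\rho$ is \emph{Steinberg} at $v$ if the corresponding ratio of eigenvalues of $\rho(\mathrm{Frob}\, v)$ equals $\Nm v$. A lift to a domain that ramifies at $v$ is automatically Steinberg at $v$ (Lemma \ref{lem:local}).

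A \emph{level} is a finite set $Q$ of admissible primes. Proportions of levels are natural densities with respect to the norm $\prod_{v \in Q} \Nm v$. We take $R_Q$ to be the universal ring for deformations that satisfy the local conditions on $\Sigma$, are Steinberg on $Q$, and are unramified elsewhere.
\end{defn}

\begin{thm}
\label{thm:main}
For $100\%$ of levels $Q$, the following holds.
\begin{enumerate}
\item If $\delta < 0$, then $R_Q$ is a finite ring.
\item If $\delta \ge 0$, then $\dim R_Q = \delta + 1$ and $\dim R_Q/p = \delta$. If the $D_v$ are complete intersections, then $R_Q$ is also a complete intersection and is flat over $\Z_p$.
\end{enumerate}
\end{thm}

\begin{cor}
\label{cor:three}
Take $G = \GL_n$. Each of the following holds for $100\%$ of levels $Q$.
\begin{enumerate}
\item With no conditions on $\Sigma$, the ring $R_Q$ is a flat complete intersection of relative dimension $[F:\QQ](n^2-1) - \sum_{v \mid \infty} h^0_v$.
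\item Suppose $\rb$ and $\psi$ are unramified over $p$, and require deformations to be unramified over $p$. Then $R_Q$ is finite.
\item Suppose $n \ge 3$ or $F$ has a complex place. Fix $a \ge 0$ and a finite extension $F'/F$. Then $\rb$ has no lift to $\GL_n(\overline{\Z}_p)$ that ramifies outside $\Sigma$ exactly at $Q$ and becomes semistable at the places of $F'$ over $p$ with Hodge--Tate weights in $[-a, a]$.
\end{enumerate}
\end{cor}
\begin{proof}
The ring $H_v$ is a flat complete intersection. Its contribution to $\delta$ is $0$ for $v \nmid p$ \cite[Theorem 2.5]{Sho18} and $[F_v:\QQ_p](n^2-1)$ for $v \mid p$ \cite{BIP23}. This gives (1). The unramified condition contributes $0$, so $\delta = -\sum_{v \mid \infty} h^0_v < 0$ in (2).

For (3), we use Kisin's rings \cite{Kis08} over $p$, which we may assume are nonzero. They contribute at most $[F:\QQ]\, n(n-1)/2$. A real place has $h^0_v \ge n^2/2 - 1$ and a complex place has $h^0_v = n^2 - 1$, so $\delta < 0$.
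\end{proof}

The dimension in (1) is the one in Mazur's conjecture with fixed determinant. The conclusion of (2) is predicted by Boston's strengthening of the unramified Fontaine--Mazur conjecture \cite{Bos99}.

\begin{ex}
Take $\rb = E[p]$ for a non-CM elliptic curve $E/F$ and a large prime $p$. If $F = \QQ$, then every level $Q$ is realized by a weight two newform congruent to $E$ \cite{DT94}. If $F$ has a complex place, Corollary \ref{cor:three} shows that $0\%$ of levels are realized by a lift that has cyclotomic determinant and is crystalline over $p$ with the weights of $E$. For imaginary quadratic $F$, this agrees with the expectation that level raising usually produces only torsion classes \cite{CV19}.
\end{ex}

\subsection{Selmer groups in a congruence class}
When $\delta = 0$, lifts do exist, and we may ask Goldfeld's question about them. These lifts are not twists of a single representation.

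\begin{thm}
\label{thm:Selmer}
Suppose that $F$ is totally real, that $G = \GSp_n$ with $n \ge 4$, and that $\psi$ is the cyclotomic character. Suppose that $p$ is unramified in $F$ and that $H^0(G_v, \rb) = 0$ for all $v \in \Sigma$ prime to $p$. Fix an integer $a$ with $1 \le a < p/10$.

Given a level $Q$, take $\mathscr{F}(Q)$ to be the set of lifts of $\rb$ to $G(\overline{\Z}_p)$ that are crystalline over $p$ with weights in $[-a, a]$ and ramify outside $\Sigma$ exactly at $Q$. Then, for $50\%$ of levels $Q$, the Bloch--Kato Selmer group $H^1_f(F, \rho \otimes \overline{\QQ}_p)$ is zero for every $\rho \in \mathscr{F}(Q)$. For the other $50\%$, it has dimension one for every $\rho \in \mathscr{F}(Q)$.
\end{thm}

\begin{rmk}
Suppose $\rb$ has one crystalline lift with distinct weights in this range. Then Theorem \ref{thm:main} applies with $\delta = 0$, and it gives a Steinberg lift for almost every $Q$. This lift is pure by potential automorphy \cite{BLGGT14}, so it ramifies at every prime in $Q$. So $\mathscr{F}(Q)$ is almost always nonempty.
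\end{rmk}

\begin{rmk}
These are statements about density among admissible levels. They decide nothing at an individual level, and we do not treat analytic ranks. They do not reach the family of all elliptic curves ordered by height.
\end{rmk}

\subsection{Earlier work and the method}
For odd polarized representations, automorphy lifting theorems control deformation rings at every level under suitable hypotheses \cite{BLGGT14}. Allen and Calegari \cite{AC14} use such theorems to prove cases of Boston's conjecture, and Calegari and Geraghty \cite{CG18} extend the method to some situations with $\delta < 0$. The content of Theorem \ref{thm:main} lies in the cases these methods do not cover, such as fields of mixed signature.

Admissible primes and their use in killing Selmer groups are due to Ramakrishna \cite{Ram02}; see \cite{Pat16} for general groups and \cite{BD05} for Selmer groups of modular forms. That method produces carefully chosen levels. Mod $p$ Selmer groups of congruent modular forms are studied in \cite{LHL16, Ray25}. The idea that Galois-theoretic relations should look random appears as a heuristic in \cite{BE11, WWE20}.

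We show that the equations of $R_Q$ behave like random power series. Our grids and our layer-by-layer strategy come from Smith's work \cite{Smi22, Smi25}. In place of his governing expansions, we take one presentation of the ring that allows ramification at \emph{all} admissible primes up to the height bound, and we obtain each $R_Q$ from it by setting variables to zero. A coefficient of degree $m$ then depends on at most $m+1$ primes of $Q$. We choose the presentation at random among the valid ones. A commutator calculation and the Chebotarev density theorem then show that a coefficient depending on exactly $m+1$ primes does not correlate with any product of functions that each ignore one of those primes.

\subsection{Outline of the paper}
Section \ref{sec:alg} constructs the presentation. Section \ref{sec:grids} divides the levels into grids and proves the correlation estimate. We apply this estimate to the linear terms of the presentation in Section \ref{sec:linear} and to the higher terms in Section \ref{sec:higher}. The two theorems are proved in Section \ref{sec:proofs}.

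\section{Algebraic results for deformation rings}
\label{sec:alg}

We treat the two theorems together, and we refer to the setting of Theorem \ref{thm:Selmer} as the \emph{Selmer case}. In that case, we take $W = \FF_p^n$ to be the space of $\rb$, and we call an admissible prime \emph{split} if its Frobenius has eigenvalue $1$ on $W$. Outside the Selmer case, no prime is called split, and everything involving $W$ is to be ignored.

\subsection{Admissible primes}
Take $K = F(\rb, \mu_p)$ and $\Gamma = \Gal(K/F)$. The commutator subgroup of $\Gamma$ is $G'(\FF_p)$, and its index is prime to $p$. The module $\fg$ is self-dual and satisfies $[\fg, \fg] = \fg$.

There is an admissible conjugacy class in $\Gamma$. To see this, take a square in $\Gamma$ acting on $\mu_p$ by some $q \ne \pm 1$. Its coset modulo $G'(\FF_p)$ contains diagonal elements whose first and last entries have ratio $q$, and for large $p$ we may arrange that no other root takes the value $1$ or $q$. In the Selmer case, the last entry may be taken to be $1$ or $-1$, so there are both split and nonsplit classes.

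\begin{lem}
\label{lem:image}
Take $Y$ to be a direct sum of distinct modules from the list $\fg$, $\fg(1)$, $W$. If every component of $\kappa \in H^1(G_F, Y)$ is nonzero, then $\kappa(G_K) = Y$. Further, any lift of $\rb$ to $G(\Z/p^2)$ maps $G_{KF^{\mathrm{ab}}}$ onto $1 + p\fg$.
\end{lem}
\begin{proof}
The three modules are absolutely irreducible over $G'(\FF_p)$ and pairwise non-isomorphic over $\Gamma$. We have $H^1(\Gamma, Y) = 0$, by \cite{GHTT12} for $\fg$ and $\fg(1)$ and by the action of $-1$ for $W$. So the submodule $\kappa(G_K)$ surjects onto each summand and must equal $Y$.

If the last claim failed, the inclusion of $G'(\FF_p)$ would lift to $\Z/p^2$. But a transvection has no lift of order $p$ when $p \ge 5$.
\end{proof}

Fix a representative $\gamma$ of each admissible class in $\Gamma$, together with a diagonalization of $\rb(\gamma)$. A \emph{marking} of an admissible prime $v$ is a Frobenius element $\sigma_v \in G_F$ over the relevant $\gamma$, together with a lift $\tau_v$ of a generator of tame inertia in the same decomposition group.

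\begin{lem}
\label{lem:local}
Take $\rho$ to be a lift of $\rb|_{G_v}$ to a complete local ring $(A, \mm)$. After conjugation, $\rho(\sigma_v)$ is diagonal and $\rho(\tau_v) = u_\alpha(y_v)$ lies in the root group of $\alpha$. With $x_v = \alpha(\rho(\sigma_v))/\Nm v - 1$, the only constraint on these data is
\[x_v y_v = 0.\]
\end{lem}
\begin{proof}
The lift is tame, and $\rho(\sigma_v)$ can be diagonalized since it is residually regular. Write $\rho(\tau_v)$ as a product of $u_\alpha(y_v)$ with elements of the torus and of the other root groups. Take $\mathfrak{b}$ to be the ideal generated by the coordinates of these other factors. Modulo $\mm\mathfrak{b}$, the relation $\sigma_v \tau_v \sigma_v^{-1} = \tau_v^{\Nm v}$ says that a unit multiple of each such coordinate vanishes. So $\mathfrak{b} = 0$, and the relation reduces to $x_vy_v = 0$.
\end{proof}

The element $x_v$ does not depend on the marking, and $y_v$ is well defined up to a unit. They induce independent functionals on $H^1(G_v, \fg)$, the kernel of $y_v$ being the unramified subspace. The coinvariants of $\gamma$ on $\fg(1)$ form a line; fix a coordinate $\epsilon_\gamma$ on it. We scale $y_v$ so that the local Tate pairing of $\kappa$ with any unramified class $\kappa^*$ is $y_v(\kappa)\,\epsilon_\gamma(\kappa^*(\sigma_v))$.

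\subsection{One presentation for all levels}
\begin{lem}
\label{lem:aux}
There are disjoint finite sets $\Sigma_1, \Sigma_2$ of nonsplit admissible primes with the following property. Consider the Selmer structure on $\fg$ that is unrestricted on $\Sigma \cup \Sigma_2$, is given by $x_v = y_v = 0$ on $\Sigma_1$, and is unramified elsewhere. Then its Selmer group and dual Selmer group are both zero.
\end{lem}
\begin{proof}
By Lemma \ref{lem:image}, a nonzero dual Selmer class restricts nontrivially at infinitely many nonsplit admissible primes. Add such primes to $\Sigma_2$ until the dual group is zero. Then add to $\Sigma_1$, one at a time, primes where $x_v$ is nonzero on the Selmer group. By the Greenberg--Wiles formula, the dual group stays zero.
\end{proof}

The same formula gives
\[\delta_0 := \#\Sigma_1 - \#\Sigma_2 = \sum_{v \in \Sigma}(h^1_v - h^0_v) - \sum_{v \mid \infty} h^0_v.\]
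In the Selmer case we will need a third set $\Sigma_3$; otherwise it is empty. The primes in the three sets are called \emph{auxiliary}, and their markings are fixed. Their number is bounded, and their norms can be taken arbitrarily large. The upper density of the levels that meet them is then arbitrarily small, so from now on we only consider levels that avoid them.

\begin{notat}
Choose a height $H$, and take $\PP$ to be the set of admissible, non-auxiliary primes of norm at most $H$. Choose a marking for each. Take $\rho: G_F \to G(R)$ to be the universal deformation unramified outside $\Sigma \cup \Sigma_2 \cup \PP$, with no local conditions.

Take $h = \sum_{v \in \Sigma} h^1_v$, and write
\[\widehat{\bigotimes}_{v \in \Sigma} H_v = \Z_p[[T_1, \dots, T_h]]/\mathfrak{h}, \qquad D = \widehat{\bigotimes}_{v \in \Sigma} D_v.\]
Fix maps $H_v \to R$ inducing the restrictions of $\rho$. We define elements of $R$ by
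\[t_i = \begin{cases} y_i & \text{if } i \in \PP \\ x_i & \text{if } i \in \Sigma_1\end{cases} \qquad\text{and}\qquad f_j = \begin{cases} x_j & \text{if } j \in \PP \\ y_j & \text{if } j \in \Sigma_2 \\ \text{the image of } T_j & \text{if } 1 \le j \le h.\end{cases}\]
Each $y_i$ is chosen by a rule that depends only on $i$ and its marking.
\end{notat}

By Lemma \ref{lem:aux}, the $t_i$ are a basis for the dual of the mod $p$ tangent space of $R$. So there is a surjection from $P = \Z_p[[t_i : i \in \PP \cup \Sigma_1]]$ to $R$ whose kernel $\fa$ lies in $(p) + \mm^2$, where $\mm$ always denotes the maximal ideal of the ring at hand. Choose lifts of the $f_j$ to $P$, and denote them by the same symbols.

\begin{prop}
\label{prop:pres}
Take $Q \subseteq \PP$, and set $t_i = 0$ for $i \in \PP - Q$. Then
\[R_Q \cong D[[t_i : i \in Q \cup \Sigma_1]]\big/\big(f_j \text{ for } j \in Q \cup \Sigma_2,\ \ f_j - T_j \text{ for } 1 \le j \le h\big).\]
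\end{prop}
\begin{proof}
Take $\fa_0 \subseteq \fa$ to be the ideal generated by $\mathfrak{h}(f_1, \dots, f_h)$ and the products $x_vy_v$ for $v \in \PP \cup \Sigma_2$, formed using our lifts and any lift of $x_v$ for $v \in \Sigma_2$. It suffices to show that $\fa = \fa_0$. We argue as in \cite{Boc07}.

Take $R^+ = P/(\fa_0 + \mm\fa)$. By Lemma \ref{lem:local}, $\rho$ lifts to $R^+$ locally at every place. The dual Selmer group in Lemma \ref{lem:aux} is zero, so by Poitou--Tate duality a locally trivial obstruction class is trivial. So $\rho$ lifts to $R^+$, and $R^+ \to R$ has a section. This section is an isomorphism on mod $p$ tangent spaces, so it is surjective. Then $R^+ = R$, and Nakayama's lemma finishes the proof.
\end{proof}

We write $f_j \equiv A_{j0}\, p + \sum_i A_{ji} t_i \bmod \mm^2$, with coefficients in $\FF_p$.

\begin{lem}
\label{lem:recip}
There are linearly independent classes $\kappa_i \in H^1(G_F, \fg)$, one for each $t_i$, and linearly independent classes $\kappa_j^* \in H^1(G_F, \fg(1))$, one for each $f_j$, such that
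\[A_{vi} = x_v(\kappa_i) \ \text{ for } v \in \PP - \{i\} \quad\text{and}\quad A_{jv} = \epsilon_\gamma(\kappa_j^*(\sigma_v)) \ \text{ for } v \in \PP - \{j\}.\]
Each class is unramified outside $\Sigma$, the auxiliary primes, and its own index. It does not depend on the markings of the other primes in $\PP$.
\end{lem}
\begin{proof}
Take the $\kappa_i$ to be the basis of the tangent space dual to the $t_i$. The expression $\sum_i A_{ji}t_i - f_j$ is a sum of local functionals that vanishes on this tangent space. By Poitou--Tate duality, after adding multiples of the $y_v$ for $v \in \Sigma_1$, it is given by pairing with a global class $\kappa_j^*$. At $v \in \PP - \{j\}$ the functional is $A_{jv}y_v$, which gives the formula. The restrictions of $\kappa_j^*$ on $\Sigma \cup \Sigma_2$ and its ramification on $\PP$ are prescribed by $f_j$ alone. These data are linearly independent as $j$ varies, and they determine $\kappa_j^*$ by Lemma \ref{lem:aux}.
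\end{proof}

\subsection{A matrix for Selmer groups}
\label{ssec:M}
Suppose we are in the Selmer case. Then $H^1(G_v, W) = 0$ if $v$ is a nonsplit admissible prime or a place of $\Sigma$ prime to $p$.

For $v \mid p$, call a finite $G_v$-module \emph{crystalline} if it is a subquotient of a crystalline representation with weights in $[-a, a]$. Call a cohomology class crystalline if the corresponding extension is. We may assume $\rb|_{G_v}$ has a crystalline symplectic lift $T$ with weights in this range. The crystalline classes in $H^1(G_v, W)$ are then given by the reduction of $H^1_f(G_v, T)$, and they form their own orthogonal complement \cite[Proposition 3.8 and Lemma 4.5]{BK90}.

Suppose $v$ is split. Take $\mathbf{e}^+$ and $\mathbf{e}^-$ to be eigenvectors of $\rho(\sigma_v)$ with eigenvalues congruent to $\Nm v$ and $1$. We normalize them as the projections to these eigenspaces of vectors in $\Z_p^n$ that depend only on $\gamma$. Given a cocycle $c$, take $u_v$ to be the $\mathbf{e}^+$-coordinate of $c(\tau_v)$ and $w_v$ to be the $\mathbf{e}^-$-coordinate of $c(\sigma_v)$. These are coordinates on $H^1(G_v, W)$, and the unramified classes are those with $u_v = 0$. We scale $u_v$ so the Tate pairing is $u_vw_v' + w_vu_v'$.

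Start with the group of classes in $H^1(G_F, W)$ that are crystalline over $p$ and unramified elsewhere. If $w_v$ is nonzero on this group, then replacing the condition $u_v = 0$ by $w_v = 0$ lowers its dimension by one, by reciprocity. So Lemma \ref{lem:image} gives a finite set $\Sigma_3$ of split primes where this replacement makes the group zero. \emph{For $v \in \Sigma_3$, we interchange the names $u_v$ and $w_v$.}

Fix $\iota \in G_F$ with $\rho(\iota) = -1$. Every cohomology class below has a unique cocycle vanishing at $\iota$, and we always use this cocycle. Take $R^{\mathrm{cr}}$ to be the largest quotient of $R$ over whose finite quotients $\rho$ is crystalline. To a finite $R^{\mathrm{cr}}$-module $Y$, attach the group of classes in $H^1(G_F, \rho \otimes_R Y)$ that are crystalline over $p$ and unramified outside $\Sigma \cup \Sigma_2 \cup \Sigma_3 \cup \PP$. This functor is left exact, since crystalline modules are closed under sums and subquotients. So it is represented by a compact $R$-module $\HH$ carrying a universal cocycle $c$.

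The $u_v$ and $w_v$ of $c$ are elements of $\HH$. By the choice of $\Sigma_3$ and the Greenberg--Wiles formula, the $u_v$ for split $v \in \PP \cup \Sigma_3$ form a basis of $\HH/\mm\HH$. So we may choose $M_{ji} \in P$ with
\[w_j = \sum_i M_{ji} u_i,\]
where $i$ and $j$ run over the split primes in $\PP \cup \Sigma_3$. The reduction $\Mb$ of $M$ modulo $\mm$ is given by $\Mb_{ji} = w_j(c_i)$, where the $c_i \in H^1(G_F, W)$ are dual to the $u_i$. By reciprocity, $\Mb$ is alternating.

Given $Q \subseteq \PP$, take $M_Q$ to be the submatrix indexed by the split primes in $Q \cup \Sigma_3$, with $t_i$ set to zero for $i \in \PP - Q$.

\begin{lem}
\label{lem:Selmer}
Take $T$ to be a member of $\mathscr{F}(Q)$ defined over the ring of integers $\OO$ of a $p$-adic field, take $V = T \otimes \QQ_p$, and take $\pi: P \to \OO$ to be the corresponding point. Then $\dim H^1_f(F, V)$ is at most the corank of $\pi(M_Q)$, and it has the same parity as the size of $M_Q$.
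\end{lem}
\begin{proof}
A class in $H^1_f(F, T)$ gives a map $\HH \to \OO$, and it is determined by the values of the $u_i$. It is unramified outside $\Sigma \cup Q$, so $u_i = 0$ for $i \in \PP - Q$ and $w_j = 0$ for $j \in \Sigma_3$. For split $v \in Q$, we have $x_v = 0$ and $y_v \ne 0$, so $\sigma_v$ fixes $\mathbf{e}^-$ and $\tau_v$ does not. Then $H^0(G_v, V) = 0$, and so $H^1(G_v, V) = 0$. Hence $c(\sigma_v)$ lies in $(\sigma_v - 1)V$, and $w_v = 0$. This proves the bound.

Take $\varpi$ to be a uniformizer. At a split prime $v \in Q$, the local condition induced on $T/\varpi$ is the image of $H^0(G_v, V/T)$, which is the line $w_v = 0$. So the $\varpi$-torsion of $H^1_f(F, V/T)$ is the kernel of the alternating matrix $\Mb_Q$ over $\OO/\varpi$. The quotient of $H^1_f(F, V/T)$ by its divisible part has a nondegenerate alternating pairing \cite{Fla90}, and the claim about parity follows.
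\end{proof}

\section{Equidistribution in grids of levels}
\label{sec:grids}

Take $L = \log\log H$ and $e(x) = \exp(2\pi i x/p)$. We call a quantity \emph{negligible} if it is $O(\exp(-L^C))$ for every fixed $C$.

\subsection{Grids}
\begin{defn}
Call $v$ \emph{small} if $\log\log \Nm v \le L^{1/2}$. Divide the larger norms into intervals whose endpoints have ratio $1 + L^{-2}$. A \emph{grid} consists of a set $Q_0$ of small primes in $\PP$ and a product $X = \prod_{s \in S} X_s$, where each $X_s \subseteq \PP$ is the set of all primes with a given admissible class in $\Gamma$ and with norm in a given interval. We require the intervals to be distinct. A point $(v_s)_s$ of $X$ is identified with the level $Q_0 \cup \{v_s : s \in S\}$.

Take $\lambda_s$ to be $\log\log$ of the left endpoint of the interval of $X_s$. Two indices are \emph{near} if $|\lambda_s - \lambda_{s'}| \le L^{1/2}$, and are \emph{far} otherwise. A \emph{low block} is the set of $s$ with a given admissible class and $\lambda_s \in [L/5, 2L/5]$. A \emph{high block} is defined in the same way from $[3L/5, 4L/5]$. For a small constant $c_0 > 0$, we call the grid \emph{good} if
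\begin{enumerate}
\item $\#Q_0 \le L^{4/5}$, and at most $L^{4/5}$ indices are near any given index; and
\item $\#S \le 2L$, and every block has at least $c_0L$ elements.
\end{enumerate}
\end{defn}

\begin{lem}
\label{lem:grids}
Outside a subset of proportion $o(1)$, the levels of norm at most $H$ form a disjoint union of good grids.
\end{lem}
\begin{proof}
By the Selberg--Delange method, the number of these levels is asymptotic to a constant times $H(\log H)^{\eta_0 - 1}$, where $\eta_0 > 0$ is the density of the admissible primes. By inclusion--exclusion, the proportion containing one or two given primes of norm at most $H^{1/\log L}$ is $(1 + o(1))\prod (\Nm v + 1)^{-1}$. No level contains more than $\log L$ larger primes.

Chebyshev's inequality now gives (2). For (1), cover the range of $\log\log \Nm v$ by $O(L^{1/2})$ windows of length $L^{1/2}$. The number of primes of $Q$ in a window has second moment $O(L)$, so it exceeds $L^{4/5}/10$ with probability $O(L^{-3/5})$. Finally, the same count shows that only $o(1)$ of the levels have two primes in one interval, or have norm within a factor $(1 + L^{-2})^{2L}$ of $H$.
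\end{proof}

\subsection{A random presentation}
We now make the choices of Section \ref{sec:alg} at random. For each $v \in \PP$ independently, we conjugate a fixed marking by a Haar-random element of the preimage in $G_F$ of the centralizer of $\gamma$. Given the markings, we choose each lift $f_j$ and each row of $M$ independently, using Haar measure on the coset of valid choices. The ring $R_Q$ and the set $\mathscr{F}(Q)$ do not depend on these \emph{choices}.

Fix a good grid. Probabilities will refer to the choices together with an independent uniform point $Q$ of the grid, and all estimates will be uniform in the grid. We write $t_s$, $f_s$, and so on for the objects attached to the prime $v_s$.

Every element of a power series ring over $\Z_p$ has a unique expansion $\sum_\mu a_\mu \mu$, where $\mu$ runs over the monomials in $p$ and the variables and $0 \le a_\mu < p$. We call $a_\mu$ the \emph{digit} at $\mu$, and we count $p$ as a variable when defining its degree. Once the choices are made, the digits are functions on the grid with the following property.
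\begin{equation}
\label{eq:locality}
\parbox{0.85\textwidth}{The digit of $f_j$ at $\mu$ depends on $v_s$ only if $s = j$ or $t_s \mid \mu$. The digit of $M_{ji}$ at $\mu$ depends on $v_s$ only if $s \in \{i, j\}$ or $t_s \mid \mu$.}
\end{equation}

\begin{lem}
\label{lem:Cheb}
Choose $b \in S$. Take $E/F$ to be a Galois extension containing $K$ such that $[E:K]$ is a bounded power of $p$. Suppose that, outside $\Sigma$ and the auxiliary primes, $E$ ramifies at no more than $L$ primes, each with $\log\log \Nm v \le \lambda_b - L^{1/2} + 1$. Then the law of $\sigma_{v_b}$ in $\Gal(E/F)$ differs negligibly from the uniform law on the fiber over $\gamma$.
\end{lem}
\begin{proof}
For fields $E$ of bounded degree and discriminant $D_E$, and for $\log x/\log D_E$ large, \cite[Theorem 1.1]{TZ19} counts the primes of norm at most $x$ in a conjugacy class with relative error
\[O\left(e^{-c\log x/\log D_E} + e^{-c\sqrt{\log x}}\right),\]
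apart from the term coming from a possible exceptional zero. Here $\log D_E \ll Le^{-\sqrt{L}}\log x$, so this error is negligible, and it remains so on our intervals. By \cite[Theorem 3]{Sta74}, an exceptional zero belongs to a subextension of degree at most $2$ over $F$. This lies in the fixed field $K$, so its contribution is also negligible. Finally, the random marking makes $\sigma_v$ uniform on the part of its conjugacy class lying over $\gamma$.
\end{proof}

\begin{prop}
\label{prop:box}
Choose a nonempty set $I \subseteq S$ of bounded size and an index $b$ with $\lambda_b > \lambda_s + L^{1/2}$ for all $s \in I$. Take $\xi$ to be one of the following functions.
\begin{enumerate}
\item With $I = \{s\}$, a nonzero linear combination of $A_{bs}$, $A_{sb}$, and (if $b$ and $s$ are split) $\Mb_{bs}$.
\item The digit of $f_b$ at $\prod_{s \in I} t_s$.
\item With $b$ split and $s_0 \in I$ split, the digit of $M_{bs_0}$ at $\prod_{s \in I - \{s_0\}} t_s$, where $\#I \ge 2$.
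\end{enumerate}
For $s \in I \cup \{b\}$, take $\Phi_s$ to be a function of the choices and of $Q$ that is bounded by $1$ and does not depend on $v_s$. Then $\EE\left[e(\xi)\prod_s \Phi_s\right]$ is negligible.
\end{prop}
\begin{proof}
Given $v^0, v^1 \in \prod_{s \in I} X_s$, define
\[\Delta(v_b) = \sum_{\omega \in \{0,1\}^I} (-1)^{|\omega|}\, \xi\big((v_s^{\omega_s})_{s \in I},\, v_b\big).\]
Fix the choices, and apply the Cauchy--Schwarz inequality once for each index in $I \cup \{b\}$. This gives the box norm inequality of \cite{Gow07},
\[\Big|\EE_Q\, e(\xi)\prod_s \Phi_s\Big|^{2^{\#I + 1}} \le \EE_{v^0, v^1}\big|\EE_{v_b}\, e(\Delta(v_b))\big|^2.\]
We will show that the average of the right side over the choices is negligible. Up to a negligible error, we may assume $v^0_s \ne v^1_s$ for all $s$. Fix these primes and their markings.

In each case, we will find a field $E$ as in Lemma \ref{lem:Cheb} such that the expectation of $e(\Delta(v_b))$ over the lifts is a function $\Psi$ of $\sigma_{v_b} \in \Gal(E/F)$. The function $\Psi$ will not depend on the remaining markings, and it will have mean zero on the fiber over $\gamma$. This suffices. Indeed, distinct primes in $X_b$ have independent markings and lifts, so expanding the square gives $|\EE\, \Psi(\sigma_{v_b})|^2 + O(1/\#X_b)$.

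\emph{Case} (1). By Lemma \ref{lem:recip}, $\Delta(v_b)$ is a nonzero linear functional of the values at $\sigma_{v_b}$ of the nonzero classes
\[\kappa_{v^0} - \kappa_{v^1}, \qquad \kappa^*_{v^0} - \kappa^*_{v^1}, \qquad c_{v^0} - c_{v^1},\]
the last being present only for split indices. We take $E$ to be the field they cut out and apply Lemma \ref{lem:image}.

\emph{Case} (2). Take $m = \#I$. Define $P'$ and $R'$ from $P$ and $R$ by killing $\mm^{m+1}$ and all variables except the $2m$ variables attached to $v^0$ and $v^1$. These rings have bounded size. Take $E$ to be the field cut out by $\mu_{p^{m+1}}$ and the image of $\rho$ in $G(R')$.

The image of $x_{v_b}$ in $R'$ is a function $x(\sigma)$ of $\sigma = \sigma_{v_b} \in \Gal(E/F)$. The ideal $\fa$ surjects onto the kernel of $P' \to R'$. So the image of $f_{v_b}$ in $P'$ is a uniformly random lift of $x(\sigma)$, and $\Delta$ is an additive function of this lift. This defines $\Psi$.

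Take $\mathbf{t}$ to be the product of the $m$ variables attached to $v^0$. If $t$ is one of them, inertia at its prime contains an element congruent to $1 + tN$ modulo $\mm^2$, with $N \in \fg$ nonzero. Since $\fg$ is irreducible, products of conjugates of this element give every $N \in \fg$. We also have $[\fg, \fg] = \fg$. So products of $m$-fold commutators give, for every $N \in \fg$, an element $g_N \in G_K$ fixing $\mu_{p^\infty}$ with
\begin{equation}
\label{eq:comm}
\rho(g_N) = 1 + \mathbf{t}N \quad\text{in } G(R').
\end{equation}
Choose $N$ diagonal in the basis attached to $\gamma$, with $d\alpha(N) = 1$. Then $x(\sigma g_N) = x(\sigma) + \mathbf{t}$. Adding $\mathbf{t}$ is a bijection from the lifts of $x(\sigma)$ to the lifts of $x(\sigma g_N)$, whether or not $\mathbf{t}$ vanishes in $R'$, and it increases $\Delta$ by $1$. So $\Psi(\sigma g_N) = e(1)\Psi(\sigma)$, and $\Psi$ has mean zero.

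\emph{Case} (3). Define $m$, $P'$, $R'$, and $\mathbf{t}$ as above from $I - \{s_0\}$. Take $u$ and $u'$ to be the generators of $\HH$ attached to $v^0_{s_0}$ and $v^1_{s_0}$, and take $\HH'$ to be the quotient of $\HH \otimes_R R'$ by all the other generators. Enlarge $E$ by the field cut out by the image of $c$ in $\rho \otimes \HH'$. At a prime where $\rho$ is unramified over $R'$, the element $c(\tau_v)$ is killed by $\sigma_v - \Nm v$. So it is zero unless $v$ is split and $u_v \ne 0$ in $\HH'$, or $v$ is auxiliary. Hence Lemma \ref{lem:Cheb} applies to $E$.

The image of $w_{v_b}$ in $\HH'$ is a function $w(\sigma)$, and the corresponding row of $M$ gives a uniformly random lift of it to $P'u \oplus P'u'$. The values of $c$ on the kernel of $\rho$ over $R'$ form a $G_F$-stable group. By considering inertia at $v^0_{s_0}$, we see that this group contains $u\mathbf{e}$ for some $\mathbf{e}$ that is nonzero modulo $\mm$. By \eqref{eq:comm}, it contains $\mathbf{t}uN\mathbf{e}$ for every $N \in \fg$, and the vectors $N\mathbf{e}$ fill $W$. So there is $g$ in this kernel with $w(\sigma g) = w(\sigma) + \mathbf{t}u$ for all $\sigma$ over $\gamma$, and we conclude as before.
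\end{proof}

\section{The linear terms}
\label{sec:linear}

From now on, we keep only the rows and variables that belong to the level $Q$, and we write $M$ for $M_Q$. So $A$ has rows $Q \cup \Sigma_2 \cup \{1, \dots, h\}$ and columns $\{0\} \cup Q \cup \Sigma_1$. Take $A^\circ$ to be the submatrix with rows $Q \cup \Sigma_2$ and columns $Q \cup \Sigma_1$.

\begin{prop}
\label{prop:linear}
As $H \to \infty$, the dimensions of $\ker A^\circ$ and $\ker \Mb$ are bounded in probability. Further, given $C, \eta > 0$, the following holds with probability $1 - o(1)$.

Take a column vector $z$ and a row vector $\ell$, not both zero, such that $Az$ and $\ell A$ each have at most $C$ nonzero entries. Then every block $S'$ satisfies
\begin{equation}
\label{eq:balanced}
\Big|\sum_{s \in S'} e(z_s + \ell_s)\Big| \le \eta \cdot \#S'.
\end{equation}
The same holds on split blocks for $\ell = 0$ and any nonzero $z \in \ker \Mb$.
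\end{prop}
\begin{proof}
Call a row or column \emph{fixed} if it is not indexed by $S$. There are $O(L^{4/5})$ of these. Call an entry \emph{far} if it is indexed by two far elements of $S$.

Consider a character of $(A, \Mb)$ that is nontrivial on the entries attached to some far pair. Every other entry ignores one member of the pair, so the character has negligible mean by Proposition \ref{prop:box}(1). There are $\exp(O(L^2))$ characters. So, at the cost of a negligible error in total variation, we may assume that the far entries are uniform, subject to $\Mb$ being alternating, and independent of all the other entries.

Take $\mathscr{E}$ to be the event that every nonzero combination of fixed rows, or of fixed columns, of $A$ or of $\Mb$ has more than $C$ nonzero entries in $S$. This event does not involve the far entries. We claim it has probability $1 - o(1)$.

Condition on the markings of $Q_0$, and fix a combination. Its entries on a high block are independent. They are also nearly uniform by Lemmas \ref{lem:image}, \ref{lem:recip}, and \ref{lem:Cheb}, since they are the values of one nonzero cohomology class. The only case needing comment is a combination of columns with coefficients $z_i$ and $z_0 = 1$. Its entry in row $v$ is the value of $f_v/p$ at the point $t_i = pz_i$ of $P$ over $\Z/p^2$. If this point factors through $R$, we use the last part of Lemma \ref{lem:image}. If it does not, the random lift makes the entry uniform. So each combination fails with probability $O(e^{-cL})$, and there are $e^{o(L)}$ combinations. This proves the claim.

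Now condition on the entries that are not far, and assume $\mathscr{E}$. Take $N = \#S$. Call a vector \emph{spread} if it has more than $2L^{4/5}$ nonzero entries in $S$. On $\mathscr{E}$, no nonzero $z$ or $\ell$ as in the statement vanishes on all of $S$. There are $e^{o(L)}$ other vectors that are not spread. For each of them, at least $N - L^{4/5}$ entries of its product with $A$ are independent and uniform. So, with probability $1 - o(1)$, every nonzero $z$ or $\ell$ as in the statement is spread. For $C \ge h$, this includes the nonzero vectors in $\ker A^\circ$.

If $z$ is spread, the entries of $Az$ in $S$ are independent and uniform. On $\mathscr{E}$, the fixed rows of $A^\circ$ are linearly independent, so they are satisfied by $p^{N + \delta_0}$ vectors. The expected number of spread vectors in $\ker A^\circ$ is therefore at most $p^{\delta_0}$, and this kernel is bounded in probability.

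Suppose $z$ and $\ell$ are both spread. A linear relation among the contributions of the far entries to $(Az, \ell A)$ on $S$ is a pair $(\phi, \phi')$ with
\[\phi_j z_i + \ell_j \phi'_i = 0 \quad\text{for all far } i, j \in S.\]
Choose $i_0 \in S$ with $z_{i_0} \ne 0$. Then $\phi'_{i_0}$ determines $\phi_j$ for all $j$ far from $i_0$. Given any $i$, some $j$ with $\ell_j \ne 0$ is far from both $i$ and $i_0$. So $\phi'$ is determined, and then so is $\phi$. The relations thus form a space of dimension at most one, and $(Az, \ell A)$ takes a given value with probability at most $p^{1 - 2N}$.

There are $L^{O(1)}$ allowed values. By Hoeffding's inequality, at most $p^{2N}e^{-cL}$ pairs violate \eqref{eq:balanced}, for some $c > 0$ depending on $\eta$. So the expected number of violations is $o(1)$. If $z$ or $\ell$ is zero, the same count works with $N$ in place of $2N$.

For $\Mb$, take $N$ to be the number of split indices. The relations for a spread vector $z$ are given by $\phi_jz_i = \phi_iz_j$ for all far $i, j$, and they again have dimension at most one. So $\Mb z$ vanishes on $S$ with probability at most $p^{1-N}$, and the rest of the argument is unchanged.
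\end{proof}

\section{The higher terms}
\label{sec:higher}

\subsection{Eliminating variables}
Choose an invertible submatrix of $A^\circ$ of maximal size, by a rule depending only on $A^\circ$. It omits $r$ rows and $r + \delta_0$ columns for some $r \ge 0$. By the implicit function theorem, we may solve the equations $f_j = 0$ in its rows for the variables in its columns. Every $t_i$ then becomes an element of the maximal ideal $\mm$ of
\[\Lambda = \Z_p[[Z_1, \dots, Z_{r + \delta_0}]],\]
where the $Z_i$ are the omitted variables. The remaining $f_j$ become elements $g_1, \dots, g_{h+r}$ of $\mm$, and Proposition \ref{prop:pres} gives
\begin{equation}
\label{eq:reduced}
R_Q \cong (\Lambda \,\widehat{\otimes}\, D)\big/(g_1 - T_1, \dots, g_h - T_h,\ g_{h+1}, \dots, g_{h+r}).
\end{equation}

Take $d$ to be the corank of $\Mb$. Choose an invertible principal submatrix of $\Mb$ of maximal size, and take $B$ to be the corresponding Schur complement of $M$ over $\Lambda$. This is a $d \times d$ matrix with entries in $\mm$, and it has the same corank as $M$ at every point of $\Lambda$.

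The pair $(g, B)$ modulo $\mm^{m+1}$ depends only on the digits of $f$ and $M$ of degree at most $m$. To describe its dependence on the digits of top degree, we define three families of vectors, which depend only on $A$ and $\Mb$.
\begin{itemize}
\item Take $\theta_i$ to be the class of $t_i$ in $\mm/\mm^2$.
\item Take $\ell_j \in \FF_p^{h+r}$ to be the $j^{\text{th}}$ column of the matrix that is the identity on the $h + r$ remaining rows and whose product with $A$ vanishes on the eliminated columns.
\item Take $\beta_i \in \FF_p^d$ to be the vector of $i^{\text{th}}$ entries of the basis of $\ker \Mb$ that is the standard basis on the $d$ omitted indices.
\end{itemize}
Take $\mu$ to be a monomial of degree $m \ge 2$, and write $\mu(\theta)$ for its class in $\mm^m/\mm^{m+1}$. Linearizing the two eliminations shows that, modulo $\mm^{m+1}$,
\begin{equation}
\label{eq:variation}
\begin{aligned}
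&\text{adding } \mu \text{ to } f_j \text{ adds } \mu(\theta)\,\ell_j \text{ to } g, \text{ and}\\
&\text{adding } \mu \text{ to } M_{ji} \text{ adds } \mu(\theta)\,\beta_j\beta_i^{\top} \text{ to } B.
\end{aligned}
\end{equation}

A nonzero functional on $\mm/\mm^2$, evaluated at $p$ and the $t_i$, gives a nonzero vector $z$ such that $Az$ is supported on the $h + r$ remaining rows. A nonzero functional of the $\ell_j$ gives a nonzero vector $\ell$ such that $\ell A$ is supported on $r + \delta_0 + 1$ columns. So Proposition \ref{prop:linear} and Fourier inversion show the following. Given $r$, $d$, and $m$, outside an event of probability $o(1)$,
\begin{equation}
\label{eq:rich}
\parbox{0.85\textwidth}{$(\theta_s, \ell_s)$ takes every value at least $m$ times on every block, and $\beta_s$ takes every value on every split block.}
\end{equation}

\subsection{Equidistribution}
Write $g^{(m)}$ and $B^{(m)}$ for the parts of $g$ and $B$ given by the digits of degree $m$. We view their entries as elements of $\mm^m/\mm^{m+1}$.

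\begin{defn}
Call an $\FF_p$-linear functional $\chi$ of $B^{(m)}$ \emph{asymmetric} if there are $\beta, \beta' \in \FF_p^d$ and a product $\Theta$ of $m$ elements of $\mm/\mm^2$ such that
\[\chi(\Theta\,\beta'\beta^\top) \ne 0 \quad\text{and}\quad \chi(\Theta\,\beta\beta'^\top) = 0.\]
\end{defn}

\begin{prop}
\label{prop:higher}
Fix $r$, $d$, and $m \ge 2$. Take $\Psi$ to be a function of $(g, B)$ modulo $\mm^m$, extended by zero to the other values of $(r, d)$. Take linear functionals $\phi$ and $\chi$, and suppose either that $\phi \ne 0$ and $\chi = 0$, or that $\chi$ is asymmetric. Then
\[\EE\left[\Psi \cdot e\big(\phi(g^{(m)}) + \chi(B^{(m)})\big)\right] = o(1).\]
\end{prop}
\begin{proof}
Suppose first that $\chi = 0$. We split the expectation according to the values of all digits of $f$ and $M$ of degree less than $m$. There are $\exp(L^{O(1)})$ cases. These values determine $\Psi$ and the vectors $\theta_s$, $\ell_s$, $\beta_s$. So it suffices to show that each case satisfying \eqref{eq:rich} makes a negligible contribution.

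The space $\mm^m/\mm^{m+1}$ is spanned by products. So we may choose a set $I$ of $m$ indices in a low nonsplit block and an index $b$ in a high nonsplit block with
\[\ell_s = 0 \text{ for all } s \in I \quad\text{and}\quad \phi\Big(\ell_b\prod_{s \in I}\theta_s\Big) \ne 0.\]
By \eqref{eq:locality}, each digit we have specified ignores one of the $m + 1$ indices in $I \cup \{b\}$. For the digits of $M$, this uses that these indices are nonsplit. So the indicator function of our case is a product of functions $\Phi_s$ as in Proposition \ref{prop:box}.

By \eqref{eq:variation}, $\phi(g^{(m)})$ agrees in this case with an affine function of the degree $m$ digits of $f$. The only such digits that involve every index in $I \cup \{b\}$ are the digits of $f_j$ at $\prod_{s \in I \cup \{b\} - \{j\}} t_s$ for $j \in I \cup \{b\}$. Their coefficients are zero for $j \in I$ and nonzero for $j = b$. We absorb all other digits into the $\Phi_s$ and apply Proposition \ref{prop:box}(2), which holds equally for any nonzero multiple of $\xi$.

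Now suppose $\chi$ is asymmetric. We split according to the digits of $f$ of degree at most $m$ and the digits of $M$ of degree less than $m$. Each of these involves at most $m + 1$ indices, and together they determine $g^{(m)}$. Choose $m$ indices in a low nonsplit block whose $\theta_s$ have product $\Theta$, a low split index $s_0$ with $\beta_{s_0} = \beta$, and a high split index $b$ with $\beta_b = \beta'$.

Only two digits of $M$ of degree $m$ involve all $m + 2$ of these indices, one in $M_{bs_0}$ and one in $M_{s_0b}$. By \eqref{eq:variation}, the first appears in $\chi(B^{(m)})$ with a nonzero coefficient and the second does not appear. We conclude by Proposition \ref{prop:box}(3).
\end{proof}

\section{Dimensions and Selmer ranks}
\label{sec:proofs}

Choose $Q$ uniformly from the levels of norm at most $H$. The pair $(g, B)$ takes values in a disjoint union of compact spaces indexed by $(r, d)$. By Lemma \ref{lem:grids} and Proposition \ref{prop:linear}, its laws are tight as $H \to \infty$. Take $\mathbb{P}$ to be any subsequential weak limit. To prove that an open condition on $(g, B)$ holds with probability tending to one, it suffices to prove that it holds almost surely for every such $\mathbb{P}$.

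Fix $r$ and $d$. Proposition \ref{prop:higher} gives the following for all $m \ge 2$.
\begin{enumerate}
\item[(a)] Under $\mathbb{P}$, $g^{(m)}$ is uniform and independent of $(g, B)$ modulo $\mm^m$.
\item[(b)] If $\chi$ is asymmetric, then $\chi(B^{(m)})$ is uniform in $\FF_p$ given $B$ modulo $\mm^m$ and all of $g$.
\end{enumerate}
The proposition gives (b) directly with $g$ taken modulo $\mm^{m+1}$. The later digits of $g$ may be added to the conditioning because, by (a), they are independent of $(g, B)$ modulo $\mm^{m+1}$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Condition on $g$ modulo $\mm^2$. By (a), the $g_k$ are then independent and Haar distributed on cosets of $\mm^2 \subseteq \Lambda$. The ring $\Lambda \widehat{\otimes} D$ is flat over $\Z_p$ and has dimension
\[\dim D + r + \delta_0 = \delta + 1 + h + r.\]
Take $C$ to be this ring if $\delta < 0$, and its quotient by $p$ if $\delta \ge 0$. We impose the $h + r$ equations of \eqref{eq:reduced} on $C$ one at a time.

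Suppose a prime $\mathfrak{p}$ of $C$ does not contain the image of $\mm$. Then its preimage in $\mm^2$ has infinite index, so the next equation almost surely lies outside $\mathfrak{p}$. By induction, after $k$ equations, almost surely every minimal prime not containing $\mm$ has dimension at most $\dim C - k$. After all the equations, a prime containing $\mm$ also contains the $T_j$ and so is maximal. The final quotient therefore has dimension at most $\max(0, \dim C - h - r)$ almost surely.

This bound is an open condition on $g$, since an ideal of finite colength is unchanged by a small enough change in its generators. So, for $100\%$ of levels, $R_Q$ is finite if $\delta < 0$, and $\dim R_Q/p \le \delta$ if $\delta \ge 0$.

In the latter case, \eqref{eq:reduced} also gives $\dim R_Q \ge \delta + 1$, so both bounds are equalities. If $D$ is a complete intersection, the $h + r$ equations and $p$ then form a regular sequence, which gives the last claim.
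\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Selmer}]
For $v \nmid p$, take $D_v$ to be the largest reduced flat quotient of $H_v$. For $v \mid p$, take the reduced flat quotient whose points are the crystalline lifts with weights in $[-a, a]$. We may assume these rings are nonzero. By \cite[Theorem A]{BG19}, they contribute $0$ to $\delta$ for $v \nmid p$, and at most $[F_v:\QQ_p]\, n^2/4$ for $v \mid p$. Each real place has $h^0_v = n^2/4$, so $\delta \le 0$. By the previous proof, the ring \eqref{eq:reduced} is almost surely finite as a $\Z_p$-module.

Condition on $g$, and take $\pi: \Lambda \to \OO$ to be induced by one of the finitely many characteristic zero points of this ring. We claim that $\pi(B)$ almost surely has corank at most one.

If not, it has corank $k$ with positive probability for some $k \ge 2$. By martingale convergence, there is $B_0$ with $\pi(B_0)$ of corank $k$ such that
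\begin{equation}
\label{eq:density}
\lim_{m \to \infty} \mathbb{P}\big(\pi(B) \text{ has corank } k \ \big|\ g,\ B \equiv B_0 \bmod \mm^m\big) = 1.
\end{equation}
Choose a $k \times d$ matrix $U$ and a $d \times k$ matrix $U'$ whose rows and columns are $\OO$-bases of the left and right kernels of $\pi(B_0)$. Choose $Z$ among $p, Z_1, \dots, Z_{r + \delta_0}$ so that $\pi(Z)$ generates $\pi(\mm)\OO$.

Suppose $B \equiv B_0 \bmod \mm^m$ and $\pi(B)$ has corank $k$. The Schur complement of the nonsingular part of $\pi(B_0)$ in $\pi(B)$ must vanish, so
\[U\,\pi(B - B_0)\,U' = O\big(\pi(Z)^{2m}\big),\]
with a constant depending only on $B_0$. For large $m$, this forces $\Xi(B^{(m)}) = \Xi(B_0^{(m)})$, where $\Xi$ is the $\FF_p$-linear map sending a matrix $Y$ over $\mm^m/\mm^{m+1}$ to the reduction of $\pi(Z)^{-m}U\pi(Y)U'$.

The reductions $\overline{U}$ and $\overline{U}{}'$ have rank $k \ge 2$. So we may choose $\beta \in \FF_p^d$ with $\overline{U}\beta \ne 0$ and $\beta^\top \overline{U}{}' \ne 0$, and then $\beta' \in \FF_p^d$ with $\overline{U}\beta'$ not proportional to $\overline{U}\beta$. The matrix
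\[\Xi(Z^m\beta'\beta^\top) = (\overline{U}\beta')(\beta^\top\overline{U}{}')\]
is then not a multiple of $\Xi(Z^m\beta\beta'^\top)$. So some asymmetric functional factors through $\Xi$. By (b), the probability in \eqref{eq:density} is at most $1/p$ for all large $m$. This contradiction proves the claim.

So, if $d \ge 2$, the quotient of \eqref{eq:reduced} by the minors of $B$ of size $d - 1$ is almost surely a finite ring. This is an open condition on $(g, B)$. By Lemma \ref{lem:Selmer}, for $100\%$ of levels, every member of $\mathscr{F}(Q)$ has a Selmer group of dimension at most one.

By the same lemma, this dimension has the parity of the number of split primes in $Q \cup \Sigma_3$. Since the split primes have positive density, the Selberg--Delange method shows that each parity occurs for $50\%$ of levels.
\end{proof}

\end{document}
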